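# The Mukai inequality for higher homotopy groups of Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex Fano manifold of dimension $n$ and pseudoindex $\iota$. We prove that
$$\sum_{j=2}^{\iota}(\iota+1-j)\operatorname{rk}\pi_j(X)\le n .$$
We also prove that the odd rational cohomology and homotopy groups of $X$ vanish in degrees $\le\iota$, and that the rational cohomology ring has no relations in degrees $\le \iota+1$. The term $j=2$ alone gives the generalized Mukai inequality. Equality holds for every minuscule homogeneous variety. The proof uses mixed Hodge theory on spaces of rational curves, and no Gromov–Witten theory.

## 1. Introduction

Let $X$ be a complex Fano manifold of dimension $n\ge1$ and Picard number $\rho$. Its *pseudoindex* $\iota$ is the minimum of $-K_X\cdot C$ over rational curves $C\subset X$. Cohomology has rational coefficients throughout.

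### Known results

The generalized Mukai conjecture [Mu, BCDD] states that $\rho(\iota-1)\le n$, with equality only for $(\mathbb P^{\iota-1})^\rho$. Wiśniewski [Wi] proved that $2\iota>n+2$ forces $\rho=1$. The conjecture was later proved for $n\le5$ [ACO], for toric varieties [Ca], and for $\iota\ge(n+3)/3$ [NO]. Fujita [Fu] conjectured a classification of the next case, $\rho(\iota-1)=n-1$, and proved its index version for $\rho\le3$ or $n\le5$. In 2026, OpenAI [OA] proved the generalized Mukai conjecture using quantum cohomology, and Li [Li] then proved Fujita's conjecture.

These results concern $\rho=b_2(X)$. To my knowledge, no comparable result was known for any higher Betti number, except where $X$ is classified or has an embedding to which a Lefschetz theorem applies.

### New results

Put $A=H^*(X)$. Choose a graded complement $G$ to $A^{>0}\cdot A^{>0}$ in $A^{>0}$, and let $g_j=\dim G^j$. Thus $g_j$ is the number of generators of $A$ in degree $j$. A *relation* is a nonzero homogeneous element of the kernel of $\Lambda G\to A$, where $\Lambda G$ is the free graded-commutative algebra on $G$.

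**Theorem A.** *Let $X$ be a complex Fano manifold of dimension $n$ and pseudoindex $\iota$.*

1. *For every odd $j\le\iota$, we have $H^j(X)=0$, and $\pi_j(X)$ is finite.*
2. *The ring $H^*(X)$ has no relation of degree $\le\iota+1$, and $\operatorname{rk}\pi_j(X)=g_j$ for $j\le\iota$.*
3. *We have*
$$\sum_{j=2}^{\iota}(\iota+1-j)\operatorname{rk}\pi_j(X)\le n. \tag{1.1}$$

In other words,
$$(\iota-1)\rho+(\iota-3)g_4+(\iota-5)g_6+\cdots\le n,$$
where the sum continues as long as the coefficients are positive.

**Corollary B.** *Put $\delta=n-\rho(\iota-1)$.*

1. *If $\iota\ge3$, then $b_3(X)=0$. In particular, the intermediate Jacobian of $H^3(X)$ is trivial.*
2. *We have $H^j(X)\cong H^j(\mathbb P^n)$ for all $j<2\iota-n$.*
3. *The map $\operatorname{Sym}^*H^2(X)\to H^*(X)$ is an isomorphism in degrees $\le\iota-\delta$.*
4. *If $\iota\ge4$, then $\binom{\rho+1}{2}\le b_4(X)\le\binom{\rho+1}{2}+\frac{\delta}{\iota-3}$.*

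Part 2 is a theorem of Barth–Larsen type that needs no embedding. Its case $j=2$ is Wiśniewski's theorem. Part 3 extends to every $\delta$, at the level of cohomology, Fujita's principle that near-equality in Mukai's inequality forces special structure.

### Sharpness

Equality holds in (1.1) for all minuscule varieties, listed below, and for products of those having the same pseudoindex.

| $X$ | $n$ | $\iota$ | degrees of generators |
|---|---|---|---|
| Grassmannian $\mathrm{Gr}(k,N)$, $2k\le N$ | $k(N-k)$ | $N$ | $2,4,\dots,2k$ |
| quadric $Q^{2k}$ | $2k$ | $2k$ | $2,\ 2k$ |
| spinor variety $\mathrm{OG}(k,2k)$ | $k(k-1)/2$ | $2k-2$ | $2,6,10,\dots$, at most $2k-2$ |
| $E_6/P_1$ | $16$ | $12$ | $2,8$ |
| $E_7/P_7$ | $27$ | $18$ | $2,10,18$ |

For example, the last row gives $17+9+1=27$.

The ranges of degrees are also optimal. A smooth cubic of dimension $n\ge3$ has $\iota=n-1$, and its primitive cohomology in degree $\iota+1$ has dimension $(2^{n+2}+2(-1)^n)/3$. So in degree $\iota+1$ there is neither odd vanishing nor a polynomial bound. The quadric $Q^{2k}$ has a relation of degree $\iota+2$.

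I do not classify the equality cases of (1.1). It is natural to ask whether the products above are the only ones.

### Method

Let $P$ be the space of very free rational curves joining two fixed points. A generator of degree $j$ gives a class in $H^{j-1}(P)$ of weight $j$. We show that products of these classes are nonzero, because every family of paths can be realized by rational curves (§3). A product of degree $m$ survives on a subfamily whose degenerations break off curves of degree at most about $n+m$ (§4). On the other hand, its weight forces a degeneration into a long chain (§5). Each link of the chain has degree at least $\iota$, and the theorem follows by comparison (§6).

The map to weighted projective space in §4, with its dimension count, is adapted from [OA, §3]; see also [MM]. The idea that rational curves approximate loop spaces is due to Segal [Se] and Cohen–Jones–Segal [CJS]. We use no theorem from these papers. In particular, we obtain a new proof of the inequality $\rho(\iota-1)\le n$.

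## 2. Setup and the path space

Fano manifolds are rationally connected, and rationally connected projective manifolds are simply connected [Ko, Deb]. For $\iota=1$, Theorem A follows from this. We prove it under the following weaker hypothesis, which is preserved under $X\mapsto X^k$:

> $X$ is a smooth projective rationally connected variety of dimension $n\ge1$, and $\iota\ge2$ is an integer with $-K_X\cdot C\ge\iota$ for every rational curve $C\subset X$.

Fix $x\in X$ such that every nonconstant map $\mathbb P^1\to X$ through $x$ is free [Ko, II.3.11]. Fix also a point $y\ne x$. Put
$$Z=\{f:\mathbb P^1\to X \mid f(\infty)=x,\ f^*T_X\text{ is ample}\},\qquad \operatorname{ev}(f)=f(0),\qquad P=\operatorname{ev}^{-1}(y).$$
Ampleness means that $H^1(f^*T_X(-2))=0$. Hence $Z$ is smooth and $\operatorname{ev}$ is a submersion. A connected component of $P$ whose members have anticanonical degree $d$ is a smooth quasi-projective variety of dimension $d-n$.

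The map $\operatorname{ev}$ is surjective, since any two points lie on a very free curve [Ko, IV.3.9]. To reach $x$ itself, precompose with a double cover.

Let $\Pi$ be the contractible space of continuous paths in $X$ starting at $x$. Let $\Omega\subset\Pi$ consist of the paths ending at $y$. It is homotopy equivalent to the based loop space of $X$. Restriction to the positive real axis, run from $\infty$ to $0$, defines
$$\lambda:Z\to\Pi,\qquad \lambda(P)\subset\Omega .$$

We recall the Hodge theory of $\Omega$, following [Ha] and Beilinson's construction in [DG, §3]. For $\ell\ge1$, let $Y_\ell\subset X^\ell$ be the set of $(z_1,\dots,z_\ell)$ with $z_i=z_{i+1}$ for some $0\le i\le\ell$, where $z_0=x$ and $z_{\ell+1}=y$. Evaluating a path at times $t_1\le\dots\le t_\ell$ and integrating over the simplex of such times gives
$$I_\ell:H^{m+\ell}(X^\ell,Y_\ell)\to H^m(\Omega).$$
For $\ell=1$ and $j\ge2$, this is the loop suspension $\sigma:H^j(X)\to H^{j-1}(\Omega)$.

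**Lemma 2.1.** *Let $V\subset P$ be a subvariety.*

1. *The map $\lambda^*\sigma:H^j(X)\to H^{j-1}(V)$ is a morphism of mixed Hodge structures.*
2. *The space $H^m(\Omega)$ has a mixed Hodge structure, independent of $V$, for which $\lambda^*:H^m(\Omega)\to H^m(V)$ is a morphism, and*
$$\operatorname{Gr}^W_{m+r}H^m(\Omega)\cong\operatorname{Tor}^A_r(\mathbb Q,\mathbb Q)_{m+r}.$$
*The last subscript denotes the internal degree.*

*Proof.* Since $X$ is simply connected, $I_\ell$ is an isomorphism for $\ell>m$, by the Eilenberg–Moore theorem [EM]. Transport Deligne's mixed Hodge structure through it.

The intersections of the $\ell+1$ components of $Y_\ell$ are powers of $X$ or empty. So the Mayer–Vietoris spectral sequence for $(X^\ell,Y_\ell)$ is the weight spectral sequence, and it degenerates at $E_2$ [De]. Its $E_1$ term is quasi-isomorphic to the reduced bar complex of $A$, truncated at length $\ell$ [DG, §3]. This gives the formula.

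Apply this to $(\mathbb P^1,\infty,0)$ with $m=0$, and write $Y'_\ell$ for the corresponding subvariety. We find that $H^\ell((\mathbb P^1)^\ell,Y'_\ell)=\mathbb Q(0)$ for all $\ell\ge1$. The map $\lambda^*I_\ell$ is pullback by the algebraic map of pairs
$$V\times((\mathbb P^1)^\ell,Y'_\ell)\to(X^\ell,Y_\ell),$$
followed by the Künneth projection onto $H^m(V)\otimes\mathbb Q(0)$. Both are morphisms of mixed Hodge structures. ∎

We also need two standard consequences of formality.

**Lemma 2.2.**

1. *If $\{a_i\}$ is a homogeneous basis of $G$, then the classes $\sigma(a_i)$ are part of a set of free generators of the free graded-commutative algebra $H^*(\Omega)$.*
2. *Let $J$ be the least degree of a relation. Then $\operatorname{rk}\pi_j(X)=g_j$ for $j\le J-2$. If $J$ is even, then $\operatorname{Tor}^A_{2k}(\mathbb Q,\mathbb Q)_{kJ}\ne0$ for all $k\ge1$.*

*Proof.* The manifold $X$ is formal [DGMS]. Its minimal model is therefore the bigraded model $\Lambda E$ of $A$, where $E=E_0\oplus E_1\oplus\cdots$ [HS, §3]. Here $E_0=G$, a minimal relation of degree $j$ contributes an element of $E_1$ of degree $j-1$, and $E_{\ge1}$ lies in degrees $\ge J-1$.

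The degree $j$ part of $E$ is dual to $\pi_j(X)\otimes\mathbb Q$. Let $sE$ be $E$ with degrees lowered by one. Then $H^*(\Omega)=\Lambda(sE)$, and $\sigma$ identifies $G$ with $sE_0$ [FHT, §§15–16]. Likewise $\operatorname{Tor}^A(\mathbb Q,\mathbb Q)=\Lambda(sE)$, with $sE_i$ in homological degree $i+1$. If $J$ is even, a relation of degree $J$ therefore gives a polynomial generator of homological degree $2$ and internal degree $J$. ∎

## 3. Families of paths come from rational curves

**Proposition 3.1.** *Every continuous map $[0,1]^k\to X$ lifts continuously through $\operatorname{ev}:Z\to X$. Consequently, $\lambda_*:H_*(P)\to H_*(\Omega)$ is surjective.*

*Proof.* **Step 1: lifting is an open condition.** If a map from a compact space to $X$ lifts to $Z$, then so does every uniformly close map. Indeed, choose a connection for the submersion $\operatorname{ev}$ and lift short geodesics horizontally. The closeness required depends only on the image of the given lift.

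**Step 2: nodal curves may be used.** Consider genus zero stable maps $(C,p,q,f)$ with two marked points such that
$$f(p)=x,\qquad H^1(C,f^*T_X(-p-q))=0. \tag{3.1}$$
The vanishing holds if $f^*T_X$ is nef on every component and ample on the component containing $p$. To see this, remove one at a time the end components that do not contain $q$.

As in [KSV], a *framing* is a choice of a real ray in $T_pC$ and, at each node, a real ray in the tensor product of the two tangent lines. A framed stable map has no nontrivial automorphism. Indeed, an automorphism has finite order, so preserving the framing forces it to be the identity on the component of $p$, then on the adjacent components, and so on.

Let $\widetilde Z$ be the space of framed stable maps satisfying (3.1), with $\operatorname{ev}=f(q)$. By (3.1), the deformation space of $(C,p,q,f)$ with $f(p)=x$ is smooth. Moreover, the smoothing parameters of the nodes and local coordinates of $f(q)$ are together part of a coordinate system on it. Writing the smoothing parameters in polar coordinates gives charts for $\widetilde Z$. Thus $\widetilde Z$ is a manifold with corners, and $\operatorname{ev}$ is a submersion on each stratum. Its interior is $Z/\mathbb R_{>0}$, where $\mathbb R_{>0}$ rescales the source.

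A partition of unity gives a vector field on $\widetilde Z$ that is tangent to the fibres of $\operatorname{ev}$ and points inward along every boundary face. Its flow pushes any compact family into the interior without changing $\operatorname{ev}$. The principal $\mathbb R_{>0}$-bundle $Z\to Z/\mathbb R_{>0}$ has a section. Hence a map from a compact space to $X$ that lifts to $\widetilde Z$ also lifts to $Z$.

**Step 3: an exchange of curves.** Let $f_1,\dots,f_5\in Z$ satisfy $f_1(0)=f_2(0)$ and $f_3(0)=f_4(0)$. Glue the five sources into a chain, successively at $0,\infty,0,\infty$. Mark $p=\infty$ on the first component and $q=0$ on the last. Fix one framing of this pointed curve. We obtain a point
$$\langle f_1,\dots,f_5\rangle\in\widetilde Z$$
lying over $f_5(0)$ and depending continuously on the $f_i$.

*Claim. If $\alpha,\beta\in Z$ and $\alpha(0)=\beta(0)$, then there is a path in a fibre of $\operatorname{ev}$ from $\langle\alpha,\beta,\beta,\alpha,\alpha\rangle$ to $\langle\alpha,\alpha,\alpha,\beta,\beta\rangle$, depending continuously on $(\alpha,\beta)$.*

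Let $\Gamma$ be two copies of $\mathbb P^1$ glued at $0$. The pair $(\alpha,\beta)$ defines a map $\Gamma\to X$, and both chains come from fixed stable maps to $\Gamma$. Each consists of an initial component followed by two *excursions*. An excursion is a pair of copies of one component of $\Gamma$, glued at $\infty$, with both ends over $0$. The two chains differ in the order of their excursions.

Consider the double covers $v\mapsto w(1-v^2)$, for $w\in\mathbb C^*$, with ends $v=\pm1$ lying over $0$. As $w\to\infty$, their stable limit is an excursion. As $w\to0$, it is a contracted component carrying both ends, with a double cover attached as a tail.

Deform both excursions in this way. Each chain becomes its initial component followed by a contracted stable curve with four special points: the point attaching it to the initial component, the point $q$, and the attaching points of the two tails. The two contracted curves are joined by a path in $\overline M_{0,4}$.

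Framings can be chosen continuously along these paths, taken piecewise analytic. The framings of a fixed curve form a torus, so we can also match the prescribed framings at the ends. This gives one fixed path of framed stable maps to $\Gamma$. Compose it with $\Gamma\to X$. Condition (3.1) holds throughout, because the initial component stays equal to $\alpha$ and every other component is constant or covers $\alpha$ or $\beta$. This proves the claim.

**Step 4: lifting cubes.** Write $I=[0,1]$ and use induction on $k$. The case $k=0$ is the surjectivity of $\operatorname{ev}$.

Let $g:I\times I^k\to X$ be continuous. By induction $g$ lifts on each slice $\{t\}\times I^k$, and by Step 1 it lifts on a thin slab around that slice. By compactness, it suffices to show that lifts $c$ on $[0,t]\times I^k$ and $c'$ on $[t,t']\times I^k$ yield some lift on $[0,t']\times I^k$.

For $z\in I^k$, put $\alpha=c(t,z)$ and $\beta=c'(t,z)$. Use the following lifts to $\widetilde Z$:
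$$\langle\alpha,\beta,\beta,\alpha,c(\tau,z)\rangle\quad(\tau\le t),\qquad \langle\alpha,\alpha,\alpha,\beta,c'(\tau,z)\rangle\quad(\tau\ge t).$$
At $\tau=t$, join them by the path from the claim. By Step 2 we obtain a lift to $Z$ of $g\circ(\eta\times\mathrm{id})$, where $\eta$ is a monotone parametrization of $[0,t']$ that pauses at $t$. Such an $\eta$ is a uniform limit of homeomorphisms. By Step 1, the map $g$ itself lifts on $[0,t']\times I^k$.

**Step 5: homology.** Any homology class of $\Omega$ is carried by a map $\phi:B\to\Omega$ from a finite polyhedron. Extend it to a map $\widetilde\phi:CB\to\Pi$ on the cone, and let $g:CB\to X$ be the endpoint map. The contractible polyhedron $CB$ is a retract of a cube, so $g$ has a lift $c:CB\to Z$.

Now $\lambda c$ and $\widetilde\phi$ are two lifts of $g$ to the path fibration. The base $CB$ is contractible and the fibre is connected, so they are homotopic through lifts. Restricting to $B$, we find that $c(B)\subset P$ and that $\lambda c|_B$ is homotopic to $\phi$ in $\Omega$. ∎

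## 4. Subfamilies with small degenerations

Let $(C,p,q,f)$ be a genus zero stable map with $f(p)=x$ and $f(q)=y$. Let $C_0$ be the component containing $p$. Call the connected components of $\overline{C\setminus C_0}$ the *trees* of $C$. Write $d(T)$ for the anticanonical degree of a tree $T$, and define the *cost*
$$\kappa(C)=\sum_T d(T)-\#\{T: q\notin T\}.$$
Let $\nu(C)$ be the number of nodes of $C$. Let $s(C)$ be the number of *separating* nodes, meaning those that separate $p$ from $q$.

**Lemma 4.1.** *We have $\kappa(C)\ge\iota\, s(C)$ and $2\kappa(C)\ge\iota\,\nu(C)$.*

*Proof.* By stability, every tree has a noncontracted component, so it contributes nonnegatively to $\kappa$. Cut $C$ at its separating nodes. The $s(C)$ pieces not containing $p$ lie in the tree containing $q$, and by stability each has a noncontracted component. This gives the first inequality.

Let $T$ have $k$ noncontracted components. Its contracted components have at least three special points each. So there are at most $k-1$ of them if $q\notin T$, and at most $k$ if $q\in T$. Including its attaching node, $T$ thus accounts for at most $2k-1$ nodes in the first case and $2k$ in the second. Its contribution to $\kappa$ is at least $k\iota-1\ge(2k-1)\iota/2$ in the first case, and at least $k\iota$ in the second. Summing gives the second inequality. ∎

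A *stable limit* of a subvariety $V\subset P$ is a point in the closure of its image in the moduli space of stable maps, under $f\mapsto(\mathbb P^1,\infty,0,f)$.

**Proposition 4.2.** *Let $P_0$ be a connected component of $P$, and let $m\ge0$. There is a smooth closed subvariety $V\subset P_0$, possibly disconnected, such that:*

1. *the restriction $H^m(P_0)\to H^m(V)$ is injective;*
2. *every stable limit of $V$ has cost at most $n+m$.*

*Proof.* Embed $X$ in $\mathbb P^N$ so that $x=[1:0:\dots:0]$. Let $e$ and $d$ be the projective and anticanonical degrees of the members of $P_0$.

**A map to weighted projective space.** Each $f\in P_0$ is uniquely of the form $[F_0(u):\dots:F_N(u)]$, with $F_0$ monic of degree $e$ and $\deg F_i<e$ for $i>0$. All tuples of this shape form an affine space with origin $(u^e,0,\dots,0)$. Rescaling $u$ acts on it with positive weights: the coefficients of $u^{e-i}$ have weight $i$. Let $\mathbb P_w$ be the corresponding weighted projective space. We get a morphism
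$$\theta:P_0\to\mathbb P_w,$$
whose nonempty fibres are the $\mathbb C^*$-orbits.

We define $\theta(C)$ for a stable limit $C$ of $P_0$ as well. Choose a coordinate $u$ on $C_0$ such that $p$ is at $\infty$, and such that $q$, or the tree containing $q$, is at $0$. Suppose the trees have projective degrees $e_i$ and are attached at the points $u_i$. Multiply the tuple of $f|_{C_0}$ by $\prod_i(u-u_i)^{e_i}$. The result is not the origin, since otherwise $C_0$ would be contracted and have only two special points. Let $\theta(C)$ be its class in $\mathbb P_w$.

If a one-parameter family $f_t$ in $P_0$ has stable limit $C$, then $\theta(f_t)\to\theta(C)$. To see this, contract the trees in the total space of the stable family. This gives a $\mathbb P^1$-bundle with disjoint sections $p$ and $q$. Since the map is regular along $p$, its normalized tuple extends over $t=0$. The limiting tuple defines $f|_{C_0}$. Counting the zeros of a general linear form shows that it has a common zero of order $e_i$ at each $u_i$.

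**A dimension count.** Suppose $C_0$ has anticanonical degree $d_0$. The parametrized map $f|_{C_0}$ sends $\infty$ to $x$, so it is free or constant. It therefore depends on $d_0$ parameters. Each tree not containing $q$ adds one parameter $u_i$. The tuple of $C$ thus depends on at most
$$d_0+\#\{T:q\notin T\}=d-\kappa(C)$$
parameters, with finitely many choices of discrete data. Put $b=d-n-m-1$. After dividing by $\mathbb C^*$, we see that the points $\theta(C)$ with $\kappa(C)>n+m$ lie in a closed set $\Sigma\subset\mathbb P_w$ of dimension less than $b$.

If $b\le0$, then $\Sigma$ is empty and we take $V=P_0$. Otherwise, embed $\mathbb P_w$ in a projective space $\mathbb P^L$, and let $V$ be the preimage under $\theta$ of the intersection of $b$ general hyperplanes. This intersection misses $\Sigma$, which proves assertion 2. By Bertini's theorem, $V$ is smooth of dimension $(d-n)-b=m+1$.

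**Injectivity.** Let $V'$ be an intermediate section, smooth of pure dimension $D\ge m+2$, and let $H$ be the next general hyperplane. The fibres of $\theta:V'\to\mathbb P^L$ have dimension at most one. Hence $\mathcal K=R\theta_*\mathbb Q_{V'}[D-1]$ lies in perverse degrees $\ge0$ [BBD, 4.2.4]. Artin vanishing [BBD, §4.1] gives
$$H^i_c(\mathbb P^L\setminus H,\mathcal K)=0\qquad(i<0).$$
So $H^i(\mathbb P^L,\mathcal K)\to H^i(H,\mathcal K|_H)$ is injective for $i<0$. For general $H$, the formation of $R\theta_*\mathbb Q$ commutes with restriction to $H$, by generic base change on the universal hyperplane. Thus $H^j(V')\to H^j(V'\cap\theta^{-1}H)$ is injective for $j\le D-2$, and in particular for $j=m$. This proves assertion 1. ∎

## 5. Weights are bounded by the number of nodes

**Proposition 5.1.** *Let $V$ be a smooth subvariety of a component of $P$. Suppose that every stable limit of $V$ has at most $\nu$ nodes and at most $s$ separating nodes. Let $\xi\in H^m(\Omega)$.*

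1. *We have $\lambda^*\xi\in W_{m+\nu+1}H^m(V)$.*
2. *If $\xi$ is a product of classes of the form $\sigma(a)$, then $\lambda^*\xi\in W_{m+s+1}H^m(V)$.*

*Proof.* The space of stable maps to $X$ may be very singular. We therefore extend the classes to a smooth ambient space.

**The ambient space.** Keep the embedding $X\subset\mathbb P^N$ and the degree $e$. Let $\mathcal M$ be the stack of two-pointed genus zero stable maps to $\mathbb P^N$ of degree $e$ with $f(p)=x$ and $f(q)=y$. We have $H^1(f^*T_{\mathbb P^N})=0$, and global vector fields on $\mathbb P^N$ take arbitrary values at $x$ and $y$. Hence $H^1(f^*T_{\mathbb P^N}(-p-q))=0$. So $\mathcal M$ is smooth, and the smoothing parameters of the nodes are part of local coordinate systems. Its coarse space is projective [FP].

Let $\mathcal N\to\mathcal M$ be the $\mathbb P^1$-bundle compactifying the line bundle $T_pC$. The parametrization of a member of $V$ gives a nonzero tangent vector at $p$, so $V$ maps to $\mathcal N$. Define two normal crossing divisors in $\mathcal N$:

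- $\Delta_{\rm all}$ is the union of the zero section, the infinity section and the locus of nodal curves.
- $\Delta_{\rm sep}$ is the union of the two sections and the locus of curves with a separating node.

Choose an analytic neighbourhood $U$ of $X$ in $\mathbb P^N$ with a continuous retraction $R:U\to X$. Let $\mathcal U\subset\mathcal N$ be the analytic open set of maps with image in $U$. Since the coefficients are rational, we may replace these orbifolds by their coarse spaces, which are oriented rational homology manifolds.

**Extending the classes.** A point of $\mathcal U\setminus\Delta_{\rm all}$ is a parametrized map $f:\mathbb P^1\to U$ with $f(\infty)=x$ and $f(0)=y$. Restricting $R\circ f$ to the positive real axis extends $\lambda$. Hence every class $\lambda^*\xi$ comes from $H^m(\mathcal U\setminus\Delta_{\rm all})$.

Next we show that $\lambda^*\sigma(a)$ comes from the larger space $S=\mathcal U\setminus\Delta_{\rm sep}$. Over $S$, the points $p$ and $q$ lie on the same component, and the tangent vector parametrizes that component. Contracting the trees gives a proper bimeromorphic map from the universal curve,
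$$c:\mathcal C\to S\times\mathbb P^1 .$$
Here $\mathcal C$ is a smooth orbifold, and $c^{-1}(S\times\{0,\infty\})$ is the union of the sections $p$ and $q$. The trace $Rc_*\mathbb Q\to\mathbb Q$ therefore gives a Gysin map
$$c_*:H^j(\mathcal C,p\cup q)\to H^j(S\times\mathbb P^1,S\times\{0,\infty\}).$$
For $a\in H^j(X)=H^j(X,\{x,y\})$, integrate $c_*(R\circ f)^*a$ along the positive real axis. This gives a class in $H^{j-1}(S)$. It restricts to $\lambda^*\sigma(a)$ on $V$, because $c$ is an isomorphism over the open set of irreducible curves. Products of such classes also come from $S$.

**The weight bound.** Let $(\Delta,k)$ be $(\Delta_{\rm all},\nu+1)$ in case 1 and $(\Delta_{\rm sep},s+1)$ in case 2. Choose a smooth projective compactification $i':V\hookrightarrow\overline V$, with normal crossing boundary, on which the map to $\mathcal N$ extends to a morphism $h$. Points of $h(\overline V)$ lie over stable limits of $V$. Thus $h(\overline V)\subset\mathcal U$, and at most $k$ local branches of $\Delta$ pass through any point of $h(\overline V)$.

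Let $i:\mathcal U\setminus\Delta\hookrightarrow\mathcal U$ be the inclusion. At a point of $h(\overline V)$, the stalk of $Ri_*\mathbb Q$ computes the invariants of a finite group in the cohomology of a torus of real dimension at most $k$. So $h^*Ri_*\mathbb Q$ has cohomology sheaves only in degrees $\le k$. The natural morphism $h^*Ri_*\mathbb Q\to Ri'_*\mathbb Q$ consequently factors through $\tau_{\le k}Ri'_*\mathbb Q$.

It follows that $H^m(\mathcal U\setminus\Delta)\to H^m(V)$ factors through $H^m(\overline V,\tau_{\le k}Ri'_*\mathbb Q)$. The image of this last group in $H^m(V)$ is $W_{m+k}H^m(V)$ [De, II, §3.2]. ∎

## 6. Proof of the main results

**Proposition 6.1.**

1. *If $a_1,\dots,a_r\in A^{>0}$ are homogeneous and $\sigma(a_1)\cdots\sigma(a_r)$ is a nonzero element of $H^m(\Omega)$, then*
$$(r-1)\iota\le n+m. \tag{6.1}$$
2. *If $\operatorname{Tor}^A_r(\mathbb Q,\mathbb Q)_{m+r}\ne0$, then*
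$$(r-1)\iota\le2(n+m). \tag{6.2}$$

*Proof.* The space $H^m(\Omega)$ is finite-dimensional. By Propositions 3.1 and 4.2, it injects under $\lambda^*$ into a finite direct sum of groups $H^m(V)$, where each $V$ is smooth and all its stable limits have cost at most $n+m$.

For part 1, choose such a $V$ on which the product is nonzero. Put $j_i=\deg a_i$, so that $\sum j_i=m+r$. By Lemma 2.1(1), the product lies in the image of a morphism of mixed Hodge structures
$$H^{j_1}(X)\otimes\dots\otimes H^{j_r}(X)\to H^m(V).$$
The source is pure of weight $m+r$, so the image meets $W_{m+r-1}$ only in zero. By Proposition 5.1(2), some stable limit of $V$ has at least $r-1$ separating nodes. Lemma 4.1 gives (6.1).

For part 2, Lemma 2.1(2) shows that $\operatorname{Gr}^W_{m+r}H^m(\Omega)\ne0$. Since $\operatorname{Gr}^W$ is exact, for some $V$ the image of $H^m(\Omega)$ is not contained in $W_{m+r-1}H^m(V)$. By Proposition 5.1(1), some stable limit of $V$ has at least $r-1$ nodes. Lemma 4.1 gives (6.2). ∎

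*Proof of Theorem A.* **Odd cohomology.** Suppose $0\ne a\in G^j$ with $j\le\iota$ odd. By Lemma 2.2(1), the class $\sigma(a)$ is a free generator of even degree $j-1$. Hence $\sigma(a)^r\ne0$ for all $r$. Inequality (6.1) gives
$$r(\iota+1-j)\le n+\iota\qquad\text{for all } r,$$
which is impossible. So $A$ has no odd generator of degree $\le\iota$. Therefore $H^j(X)=0$ for odd $j\le\iota$.

**Relations.** Let $J$ be the least degree of a relation, and suppose $J\le\iota+1$. A relation has no linear term, so one of degree $J$ involves only generators of degree at most $J-2$. These all have even degree, so $J$ is even. By Lemma 2.2(2) and (6.2),
$$(2k-1)\iota\le 2n+2k(J-2)\qquad\text{for all } k\ge1.$$
Letting $k\to\infty$ gives $J\ge\iota+2$, a contradiction. Hence $J\ge\iota+2$.

Lemma 2.2(2) now gives $\operatorname{rk}\pi_j(X)=g_j$ for $j\le\iota$. The homotopy groups of $X$ are finitely generated, so $\pi_j(X)$ is finite for odd $j\le\iota$. This proves parts 1 and 2.

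**The inequality.** Let $a_1,\dots,a_r$ be a homogeneous basis of $G^{\le\iota}$. By Lemma 2.2(1), the product $\sigma(a_1)\cdots\sigma(a_r)$ is nonzero. It has degree $m=\sum_{j\le\iota}(j-1)g_j$, so (6.1) gives
$$\sum_{j\le\iota}(\iota+1-j)g_j\le n+\iota .$$
To remove the error term $\iota$, apply this to $X^k$. That variety satisfies the hypothesis of §2 with the same $\iota$. It has dimension $kn$, and it has $kg_j$ generators in degree $j$. Therefore
$$k\sum_{j\le\iota}(\iota+1-j)g_j\le kn+\iota .$$
Dividing by $k$ and letting $k\to\infty$ proves (1.1). ∎

*Proof of Corollary B.* Part 1 is a case of Theorem A(1). For the other parts, note that $g_2=\rho\ge1$.

Inequality (1.1) gives $\iota\le n+1$, so $j<2\iota-n$ implies $j\le\iota$. Take an ample class as one of the generators. Any further generator of degree $j\le\iota$ forces $(\iota-1)+(\iota+1-j)\le n$, that is, $j\ge2\iota-n$. Below this degree the cohomology is thus spanned by the powers of the ample class, which are nonzero. This proves part 2.

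Subtracting the term $j=2$ from (1.1) gives
$$\sum_{3\le j\le\iota}(\iota+1-j)g_j\le\delta.$$
Hence $g_j=0$ for $3\le j\le\iota-\delta$, and $(\iota-3)g_4\le\delta$ when $\iota\ge4$. Parts 3 and 4 follow, since there are no relations in these degrees. ∎
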